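\documentclass[a4paper]{amsart}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amssymb,mathtools}
\usepackage{microtype}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\numberwithin{equation}{section}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\newcommand*{\dn}{\dim_{\mathrm{nuc}}}
\newcommand*{\cstar}{\texorpdfstring{$C^*$\nobreakdash-\hspace{0pt}}{C*-}}
\newcommand*{\sbe}{\subseteq}
\newcommand*{\sm}{\setminus}
\newcommand*{\eps}{\varepsilon}
\newcommand*{\A}{\mathcal A}
\newcommand*{\C}{\mathcal C}
\newcommand*{\E}{\mathcal E}
\newcommand*{\F}{\mathcal F}
\newcommand*{\HH}{\mathcal H}
\newcommand*{\J}{\mathcal J}
\newcommand*{\N}{\mathcal N}
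\newcommand*{\V}{\mathcal V}
\newcommand*{\uf}{\mathfrak u}
\newcommand*{\Z}{\mathbb Z}

\begin{document}
\title[Polynomial orbit growth and nuclear dimension]{\'Etale groupoids of polynomial orbit growth\\ and the nuclear dimension of their \cstar{}algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound the nuclear dimension of the \cstar{}algebra of a saturated Fell bundle over an \'etale groupoid with amenable isotropy groups, finite-dimensional unit space and orbits of polynomial growth. The bound involves only the dimension, the degree of growth and the nuclear dimensions of the algebras attached to subgroups of the isotropy groups. The groupoid need not be Hausdorff, and its isotropy need not vary continuously. It follows that every twisted \'etale groupoid of polynomial growth over a finite-dimensional space has a \cstar{}algebra of finite nuclear dimension. In particular, the theorem of Hirshberg and Wu on actions of virtually nilpotent groups holds for all partial actions.
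\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Extending their work on homeomorphisms~\cite{HW1}, Hirshberg and Wu~\cite{HW2} proved that $C_0(X)\rtimes\Gamma$ has finite nuclear dimension, in the sense of Winter and Zacharias~\cite{WZ}, whenever $X$ is finite-dimensional and $\Gamma$ is a finitely generated group of polynomial growth. No freeness or minimality is required of the action. Polynomial growth makes sense for any \'etale groupoid, and the problem arises of whether their theorem holds in that generality.

To our knowledge, this has been open even for a single partial homeomorphism. Geffen~\cite{Geffen} obtained a bound when the partial homeomorphism is minimal or globalizable, and when the space is zero-dimensional or belongs to a certain class of one-dimensional spaces. For groupoids, the basic estimate is that of Guentner, Willett and Yu~\cite{GWY} for principal groupoids of finite dynamic asymptotic dimension. Twists were allowed in~\cite{CDGHV}, and B\"onicke and Li~\cite{BL} removed principality, but finite dynamic asymptotic dimension still forces the isotropy groups to be locally finite. An Huef and Williams~\cite{aHW} admit larger isotropy groups, provided these vary continuously and are uniformly subhomogeneous. Most recently, Austad and B\"onicke~\cite{AB} have bounded the dynamic asymptotic dimension of principal ample groupoids of polynomial growth.

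Our purpose is to solve the problem, and it turns out that only the growth of the \emph{orbits} has to be polynomial. Let $G$ be a second countable \'etale groupoid, not necessarily Hausdorff, with amenable isotropy groups and with orbit growth of degree at most~$d$ (Definition~\ref{def:growth}). For every separable saturated Fell bundle $\A$ over~$G$, we prove in Theorem~\ref{thm:main} that
\begin{equation}\label{eq:main}
  \dn C^*(\A)+1\le(\dim G^{(0)}+1)\,(\lfloor d\rfloor+1)^2\,\sup_H\big(\dn C^*(\A|_H)+1\big),
\end{equation}
where $H$ runs over the finitely generated subgroups of the isotropy groups. For twisted groupoids of polynomial growth, the supremum is finite by theorems of Gromov~\cite{Gromov} and of Eckhardt and Wu~\cite{EW}. For a partial homeomorphism of~$X$, the nuclear dimension comes out to be at most $8\dim X+7$. We do not claim that these bounds are optimal.

The outline of the proof follows~\cite{HW2}. One covers the unit space by boundedly many open sets which are long in the direction of the orbits and thin across them, and one uses these to pass to the orbits, regarded as discrete spaces. The difficulty is to find the covers. For nilpotent groups they come from a packing property of balls, which a polynomial upper bound on the orbits does not provide.

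We proceed instead by repeatedly removing sets with small boundary. In the theory of graphs this is the ball carving method, see~\cite{LS}, and the asymptotic dimension of graphs of polynomial growth was bounded by related means in~\cite{Pap} and~\cite{BY}. However, balls cannot be removed one at a time near a point with infinite isotropy, because an arbitrarily small open set may meet a nearby orbit in a long chain of mutually close points. The new step is to replace balls by solutions of an isoperimetric problem with obstacles. These have a one-sided minimality property, which we call \emph{firmness}, and which survives arbitrary unions. Amenability of the isotropy allows us to spread firm sets to nearby orbits.

Sections~\ref{sec:firm} and~\ref{sec:stone} carry this out for totally disconnected spaces. Section~\ref{sec:covers} passes to finite-dimensional spaces by an induction on dimension of the kind used by Kasprowski and R\"uping~\cite{KR}. The last two sections contain the \cstar{}algebraic argument and the applications.

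\section{Firm sets in labelled graphs}\label{sec:firm}

We fix an integer $\Delta\ge1$, an involution $a\mapsto\bar a$ of $\{1,\dots,\Delta\}$ and a number $\eps>0$.

\begin{definition}
A \emph{labelled graph} is a set $W$ with partial bijections $\theta_1,\dots,\theta_\Delta$ such that $\theta_{\bar a}=\theta_a^{-1}$. An \emph{edge} from $p$ to $\theta_ap$ is a pair $(p,a)$ such that $\theta_ap$ is defined.
\end{definition}

Loops and multiple edges are allowed, and every subset of $W$ is a labelled graph by restriction. We write $e(T,T')$ for the number of edges from $T$ to~$T'$, so that $e(T,T')=e(T',T)$. For a real function $f$ on~$W$, put
$$
  \nabla f(p)=\sum_{a\,:\,\theta_ap\text{ defined}}|f(\theta_ap)-f(p)|.
$$
We shall be concerned with the formal sum
$$
  J(f)=\sum_{p\in W}\big(\nabla f(p)-\eps f(p)\big),
$$
and we write $J(E)$ for $J(1_E)$. The sum need not converge, but $J(f)-J(f')$ is a finite sum whenever $f$ and $f'$ differ at finitely many points, and only such differences are used. If $T$ is finite and disjoint from~$E$, then
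\begin{equation}\label{eq:cost}
  c_E(T):=J(E\cup T)-J(E)=2e(T,W\sm T)-4e(T,E)-\eps|T|.
\end{equation}
In particular, $c_E(T)$ does not increase when $E$ is enlarged.

\begin{definition}
Let $I\sbe S\sbe W$. We say that $S$ is \emph{firm over}~$I$ if $J(S)\le J(S\sm T)$ for every finite $T\sbe S\sm I$.
\end{definition}

\begin{lemma}\label{lem:union}
The union of a nonempty family of sets which are firm over~$I$ is firm over~$I$.
\end{lemma}
\begin{proof}
The number $J(S)-J(S\sm T)=c_{S\sm T}(T)$ depends only on which neighbours of $T$ lie in~$S$. So it is enough to treat finite unions, and hence a union $S=S_1\cup S_2$. Given a finite $T\sbe S\sm I$, put $T_2=T\cap S_2$ and $T_1=T\sm S_2$. Then
$$
  J(S)-J(S\sm T)=c_{S\sm T}(T_2)+c_{S\sm T_1}(T_1)
  \le c_{S_2\sm T_2}(T_2)+c_{S_1\sm T_1}(T_1)\le0.\qedhere
$$
\end{proof}

The next lemma compares a finite set with its image in another graph, counted with multiplicities.

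\begin{lemma}\label{lem:push}
Let $W'$ and $W$ be labelled graphs, let $E'\sbe W'$ and $E\sbe W$, and let $P\sbe W'\sm E'$ be finite. Let $q\colon P\to W\sm E$ be a map such that, for all $\gamma\in P$ and all~$a$,
\begin{enumerate}[(i)]
  \item if $\theta_aq(\gamma)$ is defined, then so is $\theta_a\gamma$;
  \item if $\theta_a\gamma\in E'$, then $\theta_aq(\gamma)$ is defined and lies in~$E$;
  \item if $\theta_a\gamma\in P$, then $\theta_aq(\gamma)$ is defined and equals $q(\theta_a\gamma)$.
\end{enumerate}
Then $c_{E'}(P)\ge\sum_{j\ge1}c_E(T_j)$, where $T_j=\{p\in W:|q^{-1}(p)|\ge j\}$.
\end{lemma}
\begin{proof}
We compare the three terms of~\eqref{eq:cost}. We have $|P|=\sum_j|T_j|$, and (ii) gives $e(P,E')\le\sum_je(T_j,E)$. Let $(p,a)$ be an edge of~$W$. By~(i), $\theta_a$ is defined on $q^{-1}(p)$. It is injective, so by~(iii) it sends at most $|q^{-1}(\theta_ap)|$ of these points into~$P$. Hence the number it sends out of $P$ is at least
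$$
  \max\big(0,|q^{-1}(p)|-|q^{-1}(\theta_ap)|\big)=|\{j:p\in T_j,\ \theta_ap\notin T_j\}|.
$$
Summing over the edges, we get $e(P,W'\sm P)\ge\sum_je(T_j,W\sm T_j)$.
\end{proof}

Minimality properties of a set yield weighted bounds on its boundary, in the following way. Sums without an index range over~$W$.

\begin{lemma}\label{lem:compare}
Let $E\sbe W$, let $u,\phi\colon W\to[0,1]$ with $\phi$ finitely supported, and put $f=(1-\phi)1_E+\phi u$. If $J(E)\le J(\{f>\sigma\})$ for all $\sigma\in(0,1)$, then
\begin{equation}\label{eq:compare}
  \sum\phi\,(\nabla1_E-\eps1_E)\le\sum\phi\,(\nabla u-\eps u)+\sum(\nabla\phi)(u+1_E).
\end{equation}
\end{lemma}
\begin{proof}
Since $f=\int_0^11_{\{f>\sigma\}}\,d\sigma$ and $\nabla f=\int_0^1\nabla1_{\{f>\sigma\}}\,d\sigma$, the hypothesis gives $J(f)-J(E)\ge0$. For an edge from $p$ to~$p'$, we have
\begin{multline*}
  f(p')-f(p)=(1-\phi(p))\big(1_E(p')-1_E(p)\big)+\phi(p)\big(u(p')-u(p)\big)\\
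  +\big(\phi(p')-\phi(p)\big)\big(u(p')-1_E(p')\big).
\end{multline*}
Take absolute values and sum, reversing the edges in the last term. The result is
$$
  \sum(\nabla f-\nabla1_E)\le\sum\phi\,(\nabla u-\nabla1_E)+\sum(\nabla\phi)(u+1_E).
$$
As $f-1_E=\phi(u-1_E)$, this implies~\eqref{eq:compare}.
\end{proof}

\section{Partitions of totally disconnected spaces}\label{sec:stone}

In this section $Y$ is a totally disconnected compact Hausdorff space, made into a labelled graph by homeomorphisms $\theta_1,\dots,\theta_\Delta$ between clopen subsets. A \emph{word} is a composition of these maps. We write $\dist$ for the graph distance in~$Y$, which is infinite between different orbits, and $B(x,k)$ for the closed balls. We assume that
\begin{enumerate}[(a)]
  \item there are $c,d\ge0$ such that $|B(x,k)|\le c(k+1)^d$ for all $x$ and~$k$;
  \item for every~$x$, the group $H_x$ of germs at $x$ of words fixing $x$ is amenable.
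\end{enumerate}

Let $D=\lfloor d\rfloor$. For $0<t\le1$ and $z\in Y$, consider the weight $w_z(p)=e^{-t\dist(z,p)}$, and write $w_z(S)=\sum_{p\in S}w_z(p)$. Summation by parts shows that
$$
  w_z(Y)\le t\sum_{k\ge0}c(k+1)^de^{-tk}\le c't^{-d},
$$
with $c'$ independent of $t$ and~$z$. Since $D+1>d$, we may fix $t$, and then an integer $L\ge1$, such that
\begin{equation}\label{eq:constants}
  13\Delta t\le1,\qquad(13\Delta t)^{D+1}c't^{-d}<\tfrac12,\qquad c(L+2)^de^{t-tL}\le t.
\end{equation}
The results of Section~\ref{sec:firm} will be applied with $\eps=6\Delta t$ to clopen subgraphs $W\sbe Y$. The symbols $\nabla$, $J$ and $c_E$, as well as firmness, then refer to~$W$.

We begin with the only point at which (b) is used.

\begin{lemma}\label{lem:spread}
Let $I\sbe U\sbe W$ be clopen and let $x\in Y$. Let $T\sbe U\sm I$ be a finite subset of the orbit of~$x$ such that $c_I(T)<c_I(T')$ for every proper subset $T'$ of~$T$. Then there is a clopen set~$S$, firm over~$I$, with $I\cup T\sbe S\sbe U$.
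\end{lemma}
\begin{proof}
If $T$ is empty, take $S=I$. Otherwise choose $\kappa>0$ with $c_I(T')\ge c_I(T)+\kappa$ for all proper subsets~$T'$.

The germs at $x$ of words defined at $x$ form a labelled graph under composition on the left. The group $H_x$ acts freely on the right, and its orbits are the fibres of $\mathrm{ev}\colon\gamma\mapsto\gamma(x)$. Put $W'=\mathrm{ev}^{-1}(W)$ and $I'=\mathrm{ev}^{-1}(I)$. Choose a germ $\gamma_p$ over each $p\in T$. Every edge $(p,a)$ with both ends in~$T$ determines $h_{p,a}\in H_x$ by $\theta_a\gamma_p=\gamma_{\theta_ap}h_{p,a}$. For a finite set $F\sbe H_x$, let $T_F=\{\gamma_ph:p\in T,\ h\in F\}$. Computing in~$W'$, we find
$$
  c_{I'}(T_F)=|F|\,c_I(T)+2\sum_{(p,a)}|h_{p,a}F\sm F|.
$$
By~(b) we can choose $F$ so that this is less than $|F|(c_I(T)+\kappa)$.

Let $P$ minimize $c_{I'}$ among the subsets of~$T_F$. We claim that $\mathrm{ev}(P)=T$. If not, apply Lemma~\ref{lem:push} to $q=\mathrm{ev}|_P$. The sets $T_1,\dots,T_{|F|}$ are then proper subsets of~$T$ and the remaining $T_j$ are empty. So $c_{I'}(P)\ge|F|(c_I(T)+\kappa)>c_{I'}(T_F)$, a contradiction.

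Represent each $\gamma\in P$ by a word~$\omega_\gamma$. There is a clopen neighbourhood $V$ of~$x$ on which these words are defined, and such that for every $y\in V$ the map $q_y(\gamma)=\omega_\gamma(y)$ has the following properties:
\begin{itemize}
  \item $q_y(\gamma)\in U\sm I$;
  \item $\theta_a$ maps $q_y(\gamma)$ into $W$, respectively into~$I$, if and only if it does so to~$\gamma(x)$;
  \item $q_y(\theta_a\gamma)=\theta_aq_y(\gamma)$ whenever $\gamma$ and $\theta_a\gamma$ lie in~$P$.
\end{itemize}

Let us show that $I\cup q_y(P)$ is firm over~$I$. Let $T'$ be maximal among the subsets of $q_y(P)$ on which $c_I$ attains its minimum. We have to prove that $T'=q_y(P)$. Put $E=I\cup T'$, so that $c_E(Z)>0$ for every nonempty $Z\sbe q_y(P)\sm T'$. Put $P'=q_y^{-1}(T')$. Lemma~\ref{lem:push} applies to the restriction of $q_y$ to $P\sm P'$, with $E'=I'\cup P'$. If $P\sm P'$ were nonempty, it would give
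$$
  c_{I'}(P)-c_{I'}(P')=c_{E'}(P\sm P')>0,
$$
contrary to the choice of~$P$.

By Lemma~\ref{lem:union}, the set
$$
  S=\bigcup_{y\in V}\big(I\cup q_y(P)\big)=I\cup\bigcup_{\gamma\in P}\omega_\gamma(V)
$$
is firm over~$I$. It is clopen, it lies in~$U$, and it contains $q_x(P)=T$.
\end{proof}

For $S\sbe W$, we denote by $\partial S$ the set of points of $W\sm S$ with a neighbour in~$S$.

\begin{proposition}\label{prop:step}
Let $I\sbe W$ be clopen and let $\eta>0$. There is a clopen set $S$ with $I\sbe S\sbe W$, all of whose points lie within distance $L$ of~$I$, such that
$$
  w_y(\partial S)\le13\Delta t\,w_y(S)+\eta\quad\text{for all }y\in Y.
$$
\end{proposition}
\begin{proof}
Let $\ell(p)$ be the distance from $p$ to $I$ in the graph~$W$, and let $U=\{\ell\le L\}$. Define $u=e^{-2t\ell}$ on $U$ and $u=0$ elsewhere. Then $U$ is clopen and $u$ is locally constant. Since $t\le\frac12$, on $W$ we have
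\begin{equation}\label{eq:gradients}
  \nabla w_y\le2\Delta t\,w_y\quad\text{and}\quad\nabla u\le4\Delta t\,u+\Delta e^{-2tL}1_{\{\ell\le L+1\}}.
\end{equation}
By~(a) there is an integer $\rho$ such that $w_y(Y\sm B(y,\rho))\le\eta/(10\Delta)$ for all~$y$. Let $\phi_y$ be the restriction of $w_y1_{B(y,\rho)}$ to~$W$.

Fix $x\in Y$. Among the subsets of $(U\sm I)\cap B(x,\rho)$ which minimize~$c_I$, choose a minimal one~$T$, and put $E=I\cup T$. Lemma~\ref{lem:spread} provides a clopen set~$S_x$, firm over~$I$, with $E\sbe S_x\sbe U$. If $\phi\colon W\to[0,1]$ vanishes outside $B(x,\rho)$, then each level set in Lemma~\ref{lem:compare} has the form $I\cup T'$ with $T'\sbe(U\sm I)\cap B(x,\rho)$. Therefore \eqref{eq:compare} holds for $E$, $u$ and~$\phi$. By homogeneity, it holds for every $\phi\ge0$ vanishing outside $B(x,\rho)$.

We now transport this inequality to nearby orbits. There is a neighbourhood $V_x$ of~$x$ such that, for $y\in V_x$ and words $\omega,\omega'$ of length at most $\rho+2$:
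\begin{itemize}
  \item $\omega$ is defined at $y$ if and only if it is defined at~$x$;
  \item $\omega(x)\ne\omega'(x)$ implies $\omega(y)\ne\omega'(y)$;
  \item each of $1_W$, $1_I$, $1_{S_x}$ and $u$ has the same value at $\omega(y)$ and at~$\omega(x)$.
\end{itemize}
For $y\in V_x$, the formula $\pi(\omega(y))=\omega(x)$ defines a map $B(y,\rho+2)\to B(x,\rho+2)$. On $B(y,\rho+1)$ it satisfies $\pi\theta_a=\theta_a\pi$, with equality of domains. Put $E_y=I\cup\pi^{-1}(T)\sbe S_x$, and let $\phi(p)$ be the sum of $\phi_y$ over $\pi^{-1}(p)$. For an edge $(p,a)$ of~$W$,
$$
  \phi(\theta_ap)-\phi(p)=\sum_{p'\in\pi^{-1}(p)\cap B(y,\rho+1)}\big(\phi_y(\theta_ap')-\phi_y(p')\big).
$$
Thus $\nabla\phi(p)$ is at most the sum of $\nabla\phi_y$ over $\pi^{-1}(p)$. On $W\cap B(y,\rho+1)$, the functions $u$, $\nabla u$, $1_E$ and $\nabla1_E$ pull back under $\pi$ to $u$, $\nabla u$, $1_{E_y}$ and $\nabla1_{E_y}$. So \eqref{eq:compare} for $\phi$ implies
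\begin{equation}\label{eq:first}
  \sum\phi_y(\nabla1_{E_y}-\eps1_{E_y})\le\sum\phi_y(\nabla u-\eps u)+\sum(\nabla\phi_y)(u+1_{E_y}).
\end{equation}

Cover $Y$ by finitely many of the~$V_x$, and let $S$ be the union of the corresponding~$S_x$. It is clopen, firm over~$I$ and contained in~$U$. Given $y\in Y$, choose one of these $V_x$ containing~$y$. As $I\sbe E_y\sbe S$, firmness allows us to apply Lemma~\ref{lem:compare} with $S$, $1_{E_y}$ and $\phi_y$ in place of $E$, $u$ and~$\phi$. Combining the result with~\eqref{eq:first}, we obtain
$$
  \sum\phi_y\nabla1_S\le\eps\sum\phi_y1_S+\sum\phi_y(\nabla u-\eps u)+\sum(\nabla\phi_y)(u+3\cdot1_S).
$$
Replacing $\phi_y$ by $w_y$ costs at most $(\Delta+\eps+8\Delta)\sum(w_y-\phi_y)\le\eta$. Since $\nabla1_S\ge1$ on $\partial S$ and $\eps=6\Delta t$, the estimates~\eqref{eq:gradients} give
$$
  w_y(\partial S)\le12\Delta t\,w_y(S)+\Delta e^{-2tL}w_y(\{\ell\le L+1\})+\eta.
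$$
Finally, $w_y(\{\ell\le L+1\})\le c(L+2)^de^{t(L+1)}w_y(I)$ by~(a). So the middle term is at most $\Delta t\,w_y(S)$ by~\eqref{eq:constants}.
\end{proof}

It is essential in the next result that $L$ was chosen independently of the cover.

\begin{theorem}\label{thm:partition}
For every clopen cover $V_1,\dots,V_M$ of~$Y$, there is a clopen partition $\{S_{k,i}:0\le k\le D,\ 1\le i\le M\}$ of $Y$ such that
\begin{enumerate}[(i)]
  \item every point of $S_{k,i}$ lies within distance $L$ of~$V_i$;
  \item no edge joins $S_{k,i}$ to $S_{k,j}$ when $i\ne j$.
\end{enumerate}
\end{theorem}
\begin{proof}
Put $\eta=1/(2M(D+1))$ and $W_0=Y$. Given the clopen set~$W_k$, start with $W=W_k$ and do the following for $i=1,\dots,M$. Apply Proposition~\ref{prop:step} to $I=V_i\cap W$, call the resulting set~$S_{k,i}$, and delete $S_{k,i}\cup\partial S_{k,i}$ from~$W$. Each boundary is taken in the current~$W$ and is clopen.

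At the end $W$ is empty, and (i) and (ii) hold for this~$k$. Moreover, $W_k$ is the disjoint union of the $S_{k,i}$ and of $W_{k+1}:=\bigcup_i\partial S_{k,i}$. Hence $w_y(W_{k+1})\le13\Delta t\,w_y(W_k)+M\eta$ for every~$y$. By~\eqref{eq:constants},
$$
  w_y(W_{D+1})\le(13\Delta t)^{D+1}c't^{-d}+\tfrac12<1=w_y(y).
$$
So no $y$ lies in $W_{D+1}$.
\end{proof}

\section{Covers of the unit space}\label{sec:covers}

From here on, $G$ is a second countable \'etale groupoid whose unit space $X$ is locally compact and Hausdorff. We do not assume that $G$ is Hausdorff, and compact subsets of $G$ need not be closed. An open bisection $B$ determines a homeomorphism $\theta_B\colon s(B)\to r(B)$.

We call $K\sbe G$ \emph{symmetric} if $K=K^{-1}$ and $s(K)\sbe K$. Every compact set lies in a symmetric compact set. For $Z\sbe X$, write
$$
  K[Z]=Z\cup\{r(g):g\in K,\ s(g)\in Z\}.
$$
This set is open if $K$ and $Z$ are open. If $K$ is compact, then $K[Z]$ is finite, compact or closed whenever $Z$ is. For symmetric~$K$, we say that $Z$ and $Z'$ are \emph{$K$-apart} if $K[Z]\cap Z'=\emptyset$; this relation is symmetric.

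\begin{definition}\label{def:growth}
We say that $G$ has \emph{orbit growth of degree at most~$d$} if, for every symmetric compact set~$K$, there is $c$ such that $|K^k[\{x\}]|\le c(k+1)^d$ for all $x\in X$ and $k\ge1$. If the same bound holds for $|K^k\cap s^{-1}(x)|$, we say that $G$ has \emph{polynomial growth of degree at most~$d$}.
\end{definition}

The second condition implies the first. In this section and the next, we assume that $G$ has orbit growth of degree at most~$d$, that its isotropy groups are amenable, and that $\dim X\le n$. We put
$$
  D=\lfloor d\rfloor\quad\text{and}\quad N=(n+1)(D+1).
$$

Two facts about separable metrizable spaces will be needed \cite[\S\S1.2 and~1.5]{Eng}. A countable union of $F_\sigma$ subsets of dimension at most $j$ has dimension at most~$j$. If $Y\sbe X$ has dimension at most zero, then every point of $X$ has arbitrarily small open neighbourhoods whose boundaries miss~$Y$.

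\begin{lemma}\label{lem:layers}
The space $X$ is a union of $n+1$ invariant subsets of dimension at most zero.
\end{lemma}
\begin{proof}
Let $Z\sbe X$ be invariant, with $\dim Z\le j$. Choose a countable base of $Z$ whose boundaries in $Z$ have dimension at most $j-1$, and let $Z'$ be the smallest invariant set containing these boundaries. Countably many open bisections cover~$G$. So $Z'$ is a countable union of locally closed, hence $F_\sigma$, subsets of $Z$ of dimension at most $j-1$. Thus $\dim Z'\le j-1$, while $Z\sm Z'$ is invariant and has a base of clopen sets. Induction finishes the proof.
\end{proof}

\begin{lemma}\label{lem:model}
Let $Y$ be either an invariant subspace of $X$ of dimension at most zero, or the set $X$ with the discrete topology. Let $K\sbe G$ be compact. There are an integer $L$ and a symmetric open set $\Omega\supseteq K$, contained in a compact set, such that $Y_0=Y\cap s(\Omega)$ is clopen in~$Y$ and the following holds.

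For every clopen cover $V_1,\dots,V_M$ of~$Y_0$, there is a clopen partition $\{S_{k,i}:0\le k\le D,\ 1\le i\le M\}$ of $Y_0$ such that $S_{k,i}\sbe\Omega^L[V_i]$, and such that $S_{k,i}$ and $S_{k,j}$ are $\Omega$-apart for $i\ne j$.
\end{lemma}
\begin{proof}
In both cases, the open subsets of $X$ with clopen trace on $Y$ form a base of~$X$. Given $g\in K$, choose an open bisection $B'\ni g$ and an open set $O\ni s(g)$ with compact closure in~$s(B')$. In the first case, arrange that the boundary of $O$ misses~$Y$; by invariance, so does the boundary of $\theta_{B'}(O)$. Then the source and range of $B=B'\cap s^{-1}(O)$ have clopen traces on~$Y$. Take finitely many such bisections covering~$K$ and adjoin their inverses, to get $B_a\sbe B_a'$ for $a=1,\dots,\Delta$. Let $\Omega$ be the union of the $B_a$ and the~$s(B_a)$.

Let $\widehat Y$ be the Stone space of the Boolean algebra of clopen subsets of~$Y_0$. It contains $Y_0$ densely, and the $\theta_{B_a}|_{Y_0}$ extend to homeomorphisms $\theta_a$ between clopen subsets of~$\widehat Y$. The lemma follows from Theorem~\ref{thm:partition} once we verify (a) and~(b) for~$\widehat Y$.

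If finitely many words take distinct values at a point of~$\widehat Y$, then they do so at some point of~$Y_0$. This proves~(a).

Let $\xi\in\widehat Y$, regarded as an ultrafilter of clopen sets. Since $Y_0$ is relatively compact in~$X$, it has a cluster point $x\in X$. Every neighbourhood of $x$ with clopen trace has its trace in~$\xi$, so $\xi$ converges to~$x$. If $\theta_a$ is defined at~$\xi$, then $x\in s(B_a')$ and $\theta_a\xi$ converges to $\theta_{B_a'}(x)$. Consequently, if a string $\omega$ of labels gives a word fixing~$\xi$, then the corresponding product of the $B_a'$ contains an element $g_\omega$ of the isotropy group at~$x$. The assignment $\omega\mapsto g_\omega$ respects products and inverses. If $g_\omega=x$, then that product of bisections consists of units over a neighbourhood of~$x$, and the word has trivial germ at~$\xi$. So $H_\xi$ is a quotient of a subgroup of an isotropy group of~$G$, which proves~(b).
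\end{proof}

We can now prove the covering theorem.

\begin{theorem}\label{thm:cover}
For every symmetric compact set $K\sbe G$, there is a symmetric compact set $\widehat K\supseteq K$ with the following property. For every open cover $\V$ of~$X$, there are finitely many open sets $O_{l,i}\sbe X$, with $1\le l\le N$, such that
\begin{enumerate}[(i)]
  \item the sets $O_{l,i}$ cover $s(K)$;
  \item each $O_{l,i}$ is contained in $\widehat K[V]$ for some $V\in\V$;
  \item $O_{l,i}$ and $O_{l,j}$ are $K$-apart for $i\ne j$.
\end{enumerate}
\end{theorem}
\begin{proof}
By Lemma~\ref{lem:layers}, it suffices to cover $Y\cap s(K)$ using $D+1$ values of~$l$, where $Y$ is invariant of dimension at most zero. Take $\Omega$ and $L$ from Lemma~\ref{lem:model}, and let $\widehat K$ contain~$\Omega^L$. Cover the closure of $s(\Omega)$ by open sets $V_1,\dots,V_M$ with clopen traces on~$Y$, each contained in a member of~$\V$. Let $S_{k,i}$ be the resulting partition. Fix $k$ and write $S_i=S_{k,i}$. It remains to enlarge the $S_i$ to open sets $O_i\sbe\Omega^L[V_i]$ which are $K$-apart.

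Let $y\in S_i$ and $j\ne i$. The set $K[\{y\}]$ lies in $Y$ and misses~$S_j$, which is closed in~$Y$. So it misses the closure $\overline{S_j}$ in~$X$, that is, $y$ lies outside the closed set $K[\overline{S_j}]$. Hence $y$ has an open neighbourhood $Q\sbe\Omega^L[V_i]$ such that $K[\overline Q]$ misses $S_j$ for every $j\ne i$. Cover each $S_i$ by countably many such sets. Enumerate all of them as $Q_1,Q_2,\dots$, where $Q_p$ was chosen for the index~$i(p)$. Then the sets
$$
  O_i=\bigcup_{i(p)=i}\Big(Q_p\sm\bigcup_{q<p,\ i(q)\ne i}K[\overline{Q_q}]\Big)
$$
are open, contain the $S_i$ and are $K$-apart.
\end{proof}

Two partitions of unity will be derived from these results. The first one ignores the topology of~$X$. By the \emph{$K$-components} of $Z\sbe X$ we mean the components of the graph on $Z$ whose edges are the arrows of $K$ with both ends in~$Z$.

\begin{proposition}\label{prop:discrete}
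Let $K$ be symmetric and compact, and let $\delta>0$. There are functions $f_0,\dots,f_D\colon X\to[0,1]$, not necessarily continuous, such that
\begin{enumerate}[(i)]
  \item $\sum_kf_k^2=1_{s(K)}$;
  \item $|f_k(r(g))-f_k(s(g))|<\delta$ for all $g\in K$;
  \item the $K$-components of $\{f_k\ne0\}$ have bounded cardinality.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $R$ be a large integer. Apply Lemma~\ref{lem:model} to $K^{2R+1}$ and the discrete topology. The graph defined by $\Omega$ has bounded degree. So we can take for the $V_i$ a finite partition of $s(\Omega)$ in which distinct points of one set are at $\Omega$-distance greater than $2L+1$. Each $\Omega$-component of $Z_k=\bigcup_iS_{k,i}$ then lies in an $\Omega$-ball of radius~$L$. Each $K$-component of $K^R[Z_k]$ lies in $K^R[Z]$ for a single $\Omega$-component $Z$ of~$Z_k$, and so has bounded cardinality.

On $s(K)$, let $\chi_k(x)=\max(0,1-\dist_K(x,Z_k)/R)$, where $\dist_K$ is the distance in the graph defined by~$K$. At each point some $\chi_k$ equals~$1$. Put $f_k=\chi_k/(\sum_j\chi_j^2)^{1/2}$ on $s(K)$ and $f_k=0$ elsewhere. Then (i) and (iii) hold, and (ii) holds for large~$R$.
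\end{proof}

The second partition of unity is continuous. The map $\pi$ below is a version of the near orbit selection functions of~\cite{HW2}. We fix a compatible metric $d_X$ on~$X$.

\begin{definition}
Let $\C$ be a finite family of compact subsets of~$G$, and let $\delta>0$. An open set $U\sbe X$ is \emph{$(\C,\delta)$-thin} if there is a locally constant map $\pi\colon U\to X$ such that $d_X(y,\pi(y))<\delta$ for all~$y$, and such that any $C\in\C$ containing an arrow from $y\in U$ to $y'\in U$ also contains an arrow from $\pi(y)$ to~$\pi(y')$.
\end{definition}

Every finite set has a thin neighbourhood. Indeed, the sets $(r,s)(C)$ are closed in $X\times X$, so one may take small disjoint neighbourhoods of the given points and let $\pi$ collapse each to its point. Open subsets of thin sets are thin. If a symmetric set $K$ contains all members of~$\C$, then a union of thin sets which are pairwise $K$-apart is thin.

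\begin{proposition}\label{prop:thin}
Let $\C$ and $\delta$ be as above, and let $K$ be a symmetric compact set containing all members of~$\C$. There are $(\C,\delta)$-thin sets $U_1,\dots,U_N$ and functions $h_l\in C_c(U_l)$ with values in $[0,1]$, such that $\sum_lh_l=1$ on $s(K)$ and $|h_l(r(g))-h_l(s(g))|<\delta$ for all $g\in K$.
\end{proposition}
\begin{proof}
Choose symmetric sets $K\sbe\Omega\sbe K_1$ with $\Omega$ open and $K_1$ compact, and let $R$ be a large integer. Let $\widehat K$ be given by Theorem~\ref{thm:cover} for~$K_1^{2R+1}$. Each $x\in X$ has an open neighbourhood $V$ such that $\widehat K^2[V]$ lies in a thin set. To see this, take a thin neighbourhood $U$ of the finite set $\widehat K^2[\{x\}]$, and let $V=X\sm\widehat K^2[X\sm U]$.

Apply the theorem to the cover by these neighbourhoods, and put $O_l=\bigcup_iO_{l,i}$. For fixed~$l$, the open sets $\Omega^R[O_{l,i}]$ are thin and pairwise $K$-apart. So $U_l=\Omega^R[O_l]$ is thin.

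Choose $\chi_{l,0}\in C_c(O_l)$ such that at each point of $s(K)$ one of them equals~$1$. For $j<R$, choose inductively $\chi_{l,j+1}\in C_c(\Omega^{j+1}[O_l])$ equal to $1$ on $K[\supp\chi_{l,j}]$. All these functions are taken with values in $[0,1]$. For $g\in K$ we have $\chi_{l,j}(s(g))\le\chi_{l,j+1}(r(g))$. Hence the average $\chi_l$ of $\chi_{l,0},\dots,\chi_{l,R}$ changes by at most $1/(R+1)$ along an arrow of~$K$. Also $\sum_l\chi_l\ge1$ on~$s(K)$. For large~$R$, the functions $h_l=\chi_l/\max(1,\sum_j\chi_j)$ have the required properties.
\end{proof}

\section{Covariant pairs for Fell bundles}\label{sec:pairs}

Let $\A=\{\A_g\}_{g\in G}$ be an upper semicontinuous Fell bundle over~$G$; see~\cite{BE} for the definitions in the non-Hausdorff setting. We assume that $\A$ is \emph{separable}, by which we mean that its fibres are, and \emph{saturated}, meaning that $\A_g\A_{g'}$ spans a dense subspace of $\A_{gg'}$ for composable $g,g'$. Twists over $G$ correspond to bundles with one-dimensional fibres.

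Let $A=C^*(\A)$ be the full cross-sectional \cstar{}algebra. For an open bisection~$B$, let $A_B$ be the space of continuous compactly supported sections over~$B$. The spaces $A_B$ span a dense $*$-subalgebra of~$A$, and $\|a\|\le\sup_g\|a(g)\|$ for $a\in A_B$. Functions $f\in C_0(X)$ act as multipliers of~$A$, with $(fa)(g)=f(r(g))a(g)$ and $(af)(g)=f(s(g))a(g)$. We assume that
\begin{equation}\label{eq:m}
  \dn C^*(\A|_H)\le m
\end{equation}
for every finitely generated subgroup $H$ of an isotropy group of~$G$.

Let $\alpha\colon A\to\J$ be a map into a \cstar{}algebra, and let $\F\sbe A$ be finite. A \emph{$p$-coloured approximation of $\alpha$ on $\F$ within~$\eta$} consists of finite-dimensional \cstar{}algebras $F_1,\dots,F_p$, completely positive contractive (c.p.c.)\ maps $\psi_j\colon A\to F_j$ and c.p.c.\ order zero maps $\varphi_j\colon F_j\to\J$, such that
$$
  \Big\|\alpha(a)-\sum_j\varphi_j\psi_j(a)\Big\|<\eta\quad\text{for all }a\in\F.
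$$
A \cstar{}algebra has nuclear dimension less than $p$ when its identity map has such approximations for all $\F$ and~$\eta$. Nuclear dimension does not increase under quotients, is the maximum over the summands for a finite direct sum, and is unchanged on passing to a full hereditary subalgebra \cite[Proposition~2.3 and Corollary~2.8]{WZ}. We also use that c.p.c.\ order zero maps from finite-dimensional algebras lift along quotient maps \cite[Proposition~1.2.4]{Winter}.

\begin{definition}\label{def:pair}
A \emph{covariant pair} in a \cstar{}algebra $\J$ consists of a $*$-homomorphism $\alpha\colon A\to\J$ and a unital $*$-homomorphism $\iota\colon\ell^\infty(X)\to M(\J)$ such that
\begin{enumerate}[(i)]
  \item $\iota(f)\alpha(a)=\alpha(fa)$ for all $f\in C_0(X)$ and $a\in A$;
  \item $\alpha(a)\iota(E)=\iota(\theta_BE)\alpha(a)$ for all open bisections~$B$, all $a\in A_B$ and all subsets $E\sbe X$.
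\end{enumerate}
Here $\iota(E)$ stands for $\iota(1_E)$, and $\theta_BE$ for $\theta_B(E\cap s(B))$.
\end{definition}

The use of bounded pieces of orbits in the next proof goes back to \cite[Theorem~8.5]{WZ} and~\cite{HW2}, and the patching of fibres to \cite[Lemma~3.1]{Carrion}.

\begin{proposition}\label{prop:pair}
If $(\alpha,\iota)$ is a covariant pair, then $\alpha$ has $(D+1)(m+1)$-coloured approximations on every finite set $\F$ within every $\eta>0$.
\end{proposition}
\begin{proof}
By linearity and density, we may assume that each $a\in\F$ lies in $A_{B_a}$ for an open bisection~$B_a$. Choose a compact neighbourhood $C_a\sbe B_a$ of the support of~$a$, and a symmetric compact set $K$ containing all~$C_a$. By Definition~\ref{def:pair}(i), we have $\alpha(a)=\iota(r(C_a))\alpha(a)$. Together with~(ii), this shows that
\begin{equation}\label{eq:zero}
  \iota(E')\alpha(a)\iota(E)=0\quad\text{if no arrow of $C_a$ goes from $E$ to $E'$.}
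\end{equation}
Take $f_0,\dots,f_D$ from Proposition~\ref{prop:discrete}. By~(ii), $\alpha(a)\iota(f_k)=\iota(f_k\circ\theta_{B_a}^{-1})\alpha(a)$, where the function on the right is extended by zero. It differs from $f_k$ by less than $\delta$ on~$r(C_a)$. Therefore
$$
  \Big\|\alpha(a)-\sum_k\iota(f_k)\alpha(a)\iota(f_k)\Big\|\le(D+1)\delta\|a\|.
$$
As $\delta$ and $\eta$ are arbitrary, it suffices to fix $f=f_k$ and to find an $(m+1)$-coloured approximation on $\F$ within $\eta$ of the c.p.c.\ map $a\mapsto a':=\iota(f)\alpha(a)\iota(f)$.

\emph{Fibres over the set of components.}
Let $T$ be the set of $K$-components of $\{f\ne0\}$. For $T'\sbe T$, put $e(T')=\iota(\bigcup T')$. Let $\N$ be the \cstar{}algebra of all elements of $e(T)\J e(T)$ which commute with every~$e(T')$. By~\eqref{eq:zero}, we have $a'\in\N$ for $a\in\F$. For an ultrafilter $\uf$ on~$T$, let $\N_\uf$ be the quotient of $\N$ defined by the \cstar{}seminorm
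$$
  \|b\|_\uf=\inf_{T'\in\uf}\|e(T')b\|.
$$
We claim that the images in $\N_\uf$ of the elements~$a'$, for $a\in\F$, lie in a \cstar{}subalgebra $\E$ of nuclear dimension at most~$m$.

The components have bounded size, so $\uf$-almost all of them have the same size~$v$. Enumerate these as $\tau=\{z_1(\tau),\dots,z_v(\tau)\}$, and let $x_p=\lim_\uf z_p(\tau)$, a limit in the compact set~$s(K)$. The points $x_p$ need not be distinct. Let $\HH$ be the set of triples $(p,g,q)$, where $g$ is an arrow from $x_q$ to~$x_p$ such that
\begin{equation}\label{eq:follows}
  \theta_B(z_q(\tau))=z_p(\tau)\quad\text{for $\uf$-almost all }\tau,
\end{equation}
$B$ being an open bisection containing~$g$. This condition does not depend on~$B$, and $\HH$ is a groupoid with $v$ units.

Given $\gamma=(p,g,q)\in\HH$ and $b\in\A_g$, choose $a\in A_B$ with $a(g)=b$, and choose $T'\in\uf$ on which \eqref{eq:follows} holds. Then
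$$
  \alpha(a)\iota(z_q(T'))=\iota(z_p(T'))\alpha(a).
$$
The same equality holds for every subset of~$T'$, so this element lies in~$\N$. Let $\rho_\gamma(b)$ be its image in~$\N_\uf$, which does not depend on~$T'$. The image is also unchanged if $a$ is multiplied on the right by a function in $C_c(X)$ equal to $1$ near~$x_q$. By upper semicontinuity of the norm, it follows that the image has norm at most~$\|a(g)\|$ and is independent of $a$ and~$B$. The maps $\rho_\gamma$ are linear and respect products and adjoints. The product of the ranges of $\rho_\gamma$ and $\rho_{\gamma'}$ is zero when $\gamma$ and $\gamma'$ are not composable.

Let $a\in\F$, and let $T'\in\uf$ consist of components of size~$v$. The image of $a'$ is the sum over $p$ and $q$ of the images of $\iota(z_p(T'))a'\iota(z_q(T'))$. Suppose first that, for almost all~$\tau$, no arrow of $C_a$ goes from $z_q(\tau)$ to~$z_p(\tau)$. Since no arrow of $C_a$ joins different components, this term vanishes by~\eqref{eq:zero}. Otherwise $x_q\in s(C_a)$, and the arrow $g\in C_a$ with source $x_q$ defines an element $\gamma=(p,g,q)$ of~$\HH$. The term then equals
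$$
  \lim_\uf f(z_p(\tau))f(z_q(\tau))\cdot\rho_\gamma(a(g)).
$$

Let $\HH_0$ be the subgroupoid generated by the units and these finitely many~$\gamma$. Let $\E$ be the closed span of the ranges of the $\rho_\gamma$ with $\gamma\in\HH_0$. It is a \cstar{}algebra containing the images of the~$a'$. Since $\HH_0$ is finitely generated and has finitely many units, its isotropy group $H_p$ at $p$ is finitely generated. It is a subgroup of the isotropy group of $G$ at~$x_p$. The closed span $\E_p$ of the ranges of the $\rho_\gamma$ with $\gamma\in H_p$ is a quotient of $C^*(\A|_{H_p})$. Let $p$ run over representatives of the orbits of~$\HH_0$. Then $\bigoplus_p\E_p$ is a hereditary subalgebra of~$\E$, and it is full because $\A$ is saturated. So $\dn\E\le m$ by~\eqref{eq:m}, as claimed.

\emph{Patching.}
Choose an $(m+1)$-coloured approximation $(\psi_j,\varphi_j)$ of the identity of $\E$ on the images of the~$a'$, within~$\eta$. By Arveson's theorem, we may extend $\psi_j$ to~$\N_\uf$, compose it with the quotient map, and extend the result from $\N$ to~$\J$. Lift $\varphi_j$ to a c.p.c.\ order zero map into~$\N$. Keeping the same names, there is $T'\in\uf$ such that
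$$
  \Big\|e(T')\Big(a'-\sum_j\varphi_j\psi_j(a')\Big)\Big\|<\eta\quad\text{for all }a\in\F.
$$
This persists for subsets of~$T'$. By compactness of the space of ultrafilters, there is a finite partition $T=T_1\sqcup\dots\sqcup T_w$ such that the inequality holds on each $T_i$ for suitable maps $\psi_{j,i}$ and~$\varphi_{j,i}$. The $e(T_i)$ are orthogonal central projections in $M(\N)$ with sum~$1$. So the maps
$$
  a\longmapsto(\psi_{j,i}(a'))_i\quad\text{and}\quad(b_i)_i\longmapsto\sum_ie(T_i)\varphi_{j,i}(b_i)
$$
form the required approximation.
\end{proof}

\section{Nuclear dimension of cross-sectional \cstar{}algebras}

Thin sets produce covariant pairs in a quotient of a subalgebra of the sequence algebra of~$A$. This leads to~\eqref{eq:main}.

\begin{theorem}\label{thm:main}
Let $G$ be a second countable \'etale groupoid with locally compact Hausdorff unit space of dimension at most~$n$. Suppose that $G$ has amenable isotropy groups and orbit growth of degree at most~$d$. Let $\A$ be a separable saturated Fell bundle over~$G$ such that $\dn C^*(\A|_H)\le m$ for every finitely generated subgroup $H$ of an isotropy group. Then
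$$
  \dn C^*(\A)+1\le(n+1)(\lfloor d\rfloor+1)^2(m+1).
$$
The same bound holds for every quotient of $C^*(\A)$, in particular for the reduced cross-sectional algebra.
\end{theorem}
\begin{proof}
Choose compact sets $C_1,C_2,\dots$ in~$G$ such that each point of each open set $O$ is interior to some $C_\nu\sbe O$. By a partition of unity, each $A_B$ is spanned by sections supported in sets $C_\nu\sbe B$. Let $K_\nu$ be a symmetric compact set containing $C_1,\dots,C_\nu$. Apply Proposition~\ref{prop:thin} to $\{C_1,\dots,C_\nu\}$, $1/\nu$ and~$K_\nu$. We obtain thin sets $U_{l,\nu}$, with maps $\pi_{l,\nu}$, and functions $h_{l,\nu}$, for $l=1,\dots,N$.

For a \cstar{}algebra~$Q$, write $Q_\infty=\ell^\infty(\mathbb N,Q)/c_0(\mathbb N,Q)$. Then $A\sbe A_\infty$, and $A_\infty$ is an ideal of $M(A)_\infty$. The sequence $(h_{l,\nu})_\nu$ defines a positive contraction $h_l\in M(A)_\infty$. Testing on sections supported in a set $C_\nu\sbe B$, we see that $h_l$ commutes with~$A$ and that $\sum_lh_la=a$ for all $a\in A$.

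Fix $l$ and drop it from the notation. Let $\mathcal M$ be the quotient of the commutant $M(A)_\infty\cap\{h\}'$ by the ideal of its elements annihilated by~$h$. Let $\J$ be the image of $A_\infty\cap\{h\}'$, which is an ideal of~$\mathcal M$, and let $\alpha\colon A\to\J$ be the canonical map. Multiplication by $h$ induces a c.p.c.\ order zero map
$$
  \Phi\colon\J\to A_\infty\quad\text{with}\quad\Phi(\alpha(a))=ha.
$$

Choose $\chi_\nu\in C_c(U_\nu)$ with values in $[0,1]$ and equal to $1$ on $\supp h_\nu$. For $\beta\in\ell^\infty(X)$, the function $\chi_\nu\cdot(\beta\circ\pi_\nu)$ lies in $C_c(X)$, because $\pi_\nu$ is locally constant. Let $\iota(\beta)$ be the class of this sequence in~$\mathcal M$. Since $h_\nu\chi_\nu=h_\nu$, the map $\iota$ is a unital $*$-homomorphism. We let it act on the ideal~$\J$, and check that $(\alpha,\iota)$ is a covariant pair.

Every $f\in C_0(X)$ is uniformly continuous, so $h_\nu\cdot(f\circ\pi_\nu-f)\to0$ uniformly. This proves Definition~\ref{def:pair}(i).

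For~(ii), let $a\in A_B$ be supported in $C_\mu\sbe B$, and let $\nu\ge\mu$. The difference of the two sides, multiplied on the left by~$h$, is represented by the sections
$$
  g\longmapsto h_\nu(y')\Big(\chi_\nu(y)1_E(\pi_\nu(y))-\chi_\nu(y')1_{\theta_BE}(\pi_\nu(y'))\Big)a(g),
$$
where $y=s(g)$ and $y'=r(g)$. Let $g\in C_\mu$. If $h_\nu(y)$ and $h_\nu(y')$ are both nonzero, then thinness gives $\theta_B(\pi_\nu(y))=\pi_\nu(y')$, and the bracket vanishes. Otherwise $h_\nu(y')<1/\nu$. So these sections tend to zero uniformly, which proves~(ii).

Restoring the index~$l$, we have $a=\sum_{l=1}^N\Phi_l(\alpha_l(a))$ for all $a\in A$. Apply Proposition~\ref{prop:pair} to each~$\alpha_l$, and compose the order zero maps with~$\Phi_l$. This shows that the inclusion $A\to A_\infty$ has $N(D+1)(m+1)$-coloured approximations on every finite set within every~$\eta$. Lift the order zero maps to $\ell^\infty(\mathbb N,A)$ and evaluate at a large index. We obtain such approximations of the identity map of~$A$, and $N(D+1)=(n+1)(\lfloor d\rfloor+1)^2$.
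\end{proof}

For twists, the hypothesis on the isotropy can be verified using \cite[Theorem~A]{EW}, which states that the nuclear dimension of the group \cstar{}algebra of a virtually polycyclic group is bounded in terms of its Hirsch length. The passage to twisted algebras by a central extension is also taken from~\cite{EW}; we include it in order to record that the bound is uniform.

\begin{lemma}\label{lem:twisted}
For every $h$ there is $m(h)<\infty$ such that $\dn C^*(H,\sigma)\le m(h)$ for all virtually polycyclic groups $H$ of Hirsch length at most~$h$ and all circle-valued $2$-cocycles~$\sigma$.
\end{lemma}
\begin{proof}
The group $Z=H_2(H;\Z)$ is finitely generated, since $H$ is finitely presented. Its rank is at most $\binom h2$. Indeed, by the transfer it suffices to check this for a poly-$\Z$ subgroup of finite index, and for such a group it follows by induction from the Wang sequence.

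By the universal coefficient theorem, there is a class in $H^2(H;Z)$ which induces the identity map of~$Z$, and every class in $H^2(H;\mathbb T)\cong\operatorname{Hom}(Z,\mathbb T)$ is its image under a character of~$Z$. Let $\widetilde H$ be the corresponding central extension of $H$ by~$Z$. Then $C^*(H,\sigma)$ is a quotient of $C^*(\widetilde H)$, and $\widetilde H$ is virtually polycyclic of Hirsch length at most $h+\binom h2$.
\end{proof}

\begin{corollary}\label{cor:twist}
Let $\Sigma$ be a twist over a second countable \'etale groupoid $G$ with locally compact Hausdorff unit space of dimension at most~$n$.
\begin{enumerate}[(i)]
  \item Suppose that $G$ has orbit growth of degree at most~$d$, and that the finitely generated subgroups of its isotropy groups are virtually polycyclic of Hirsch length at most~$h$. Then
  $$
    \dn C^*(G,\Sigma)+1\le(n+1)(\lfloor d\rfloor+1)^2(m(h)+1).
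  $$
  \item If $G$ has polynomial growth of degree at most~$d$, then this bound holds with $h=\lfloor d\rfloor$, with no further assumption on the isotropy.
\end{enumerate}
\end{corollary}
\begin{proof}
Part (i) combines Theorem~\ref{thm:main} and Lemma~\ref{lem:twisted}. In~(ii), a finitely generated subgroup of an isotropy group has growth of degree at most~$d$. It is therefore virtually nilpotent~\cite{Gromov}, and its Hirsch length is at most its degree of growth~\cite{Bass}.
\end{proof}

\begin{corollary}
Let $X$ be a second countable locally compact Hausdorff space of finite dimension. For every partial action on $X$ of a finitely generated virtually nilpotent group~$\Gamma$, the crossed product $C_0(X)\rtimes\Gamma$ has finite nuclear dimension. For $\Gamma=\Z$, and in particular for every partial homeomorphism,
$$
  \dn\big(C_0(X)\rtimes\Z\big)\le8\dim X+7.
$$
\end{corollary}
\begin{proof}
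The crossed product is the \cstar{}algebra of the transformation groupoid~\cite{Abadie}. A compact subset of this groupoid involves only finitely many elements of~$\Gamma$, so the groupoid has polynomial growth of degree at most that of~$\Gamma$. For $\Gamma=\Z$, Theorem~\ref{thm:main} applies with $d=m=1$.
\end{proof}

Since non-Hausdorff groupoids are allowed, the theorem also applies to foliations.

\begin{corollary}
Let $(M,F)$ be a closed foliated Riemannian manifold in which the leafwise balls of radius $k$ have volume at most $c(k+1)^d$. If the holonomy groups are virtually polycyclic of bounded Hirsch length, then $C^*(M,F)$ has finite nuclear dimension.
\end{corollary}
\begin{proof}
Let $G$ be the \'etale holonomy groupoid of a complete transversal. Its reduced \cstar{}algebra is stably isomorphic to $C^*(M,F)$ by~\cite{HS}. The arrows in a compact set $K\sbe G$ are represented by leafwise paths of bounded length. Their ends lie in a compact part of the transversal, which meets each leafwise unit ball in boundedly many points. The volumes of these unit balls are bounded below. So $G$ has orbit growth of degree at most~$d$, and Corollary~\ref{cor:twist}(i) applies.
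\end{proof}

Finally, for principal groupoids the covering theorem gives finiteness of the dynamic asymptotic dimension beyond the ample case treated in~\cite{AB}.

\begin{corollary}
Let $G$ be a second countable principal \'etale groupoid with orbit growth of degree at most~$d$ and with locally compact Hausdorff unit space $X$ of dimension at most~$n$. Then its dynamic asymptotic dimension is less than $(n+1)(\lfloor d\rfloor+1)$.
\end{corollary}
\begin{proof}
Let $K$ be symmetric and compact, and take $\widehat K$ from Theorem~\ref{thm:cover}. The image of the compact set $\widehat K^3\sm X$ in $X\times X$ misses the diagonal. So $X$ is covered by open sets $V$ such that every arrow of $\widehat K^3$ with both ends in $V$ is a unit. Let $O_{l,i}\sbe\widehat K[V_{l,i}]$ be the resulting sets.

For $y\in O_{l,i}\cap s(K)$, choose $k_y\in\widehat K$ with range $y$ and source in~$V_{l,i}$. An arrow $g\in K$ with both ends in $O_l=\bigcup_iO_{l,i}$ has both ends in the same~$O_{l,i}$. Then $k_{r(g)}^{-1}gk_{s(g)}$ is a unit, so $g=k_{r(g)}k_{s(g)}^{-1}$. Hence these arrows generate a subgroupoid contained in the compact set~$\widehat K^2$. As the $N$ open sets $O_l$ cover~$s(K)$, this is the condition defining dynamic asymptotic dimension at most $N-1$ in~\cite{GWY}.
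\end{proof}

\end{document}
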